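\documentclass[12pt]{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\Hone}{\mathrm{H}^1}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\disc}{\mathrm{disc}}
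\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\vH}{\mathbf{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}

\begin{document}

\title{Malle's Problem for Connected Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Malle's conjecture, torsors, abelian Galois cohomology, Brauer--Manin obstruction}
\maketitle

\begin{abstract}
Malle's conjecture predicts the number of torsors of bounded discriminant under a finite group over a number field. In positive dimension, the corresponding count is known for $\PGL_n$, by work of Linowitz, McReynolds, Pollack and Thompson.

We solve the counting problem for every connected linear group. We obtain an asymptotic formula for a large class of heights, express its leading constant as the volume of a Brauer--Manin set, and determine the limiting distribution of the local components. The result applies to the forms of a tensor with connected reductive stabilizer, ordered by minimal discriminant. We also count all absolutely simple groups of a given type, outer and trialitarian forms included, by conductor.
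\end{abstract}

\section{Introduction}

Throughout, $k$ is a number field with set of places $\Omega_k$. For a finite place $v$, write $\cO_v$ for the valuation ring of $k_v$ and $q_v$ for the order of its residue field. If $G$ is a linear algebraic group over $k$, then $\Hone(k,G)$ is the set of isomorphism classes of $G$-torsors over $k$. Given a height function $H$ on this set, we ask for the asymptotic behaviour of
\begin{equation*}
N(B)=\#\{\xi\in\Hone(k,G):H(\xi)\leq B\}.
\end{equation*}

For a finite constant group, this is essentially the problem of counting number fields. Malle \cite{Ma04} conjectured a formula of the shape $cB^{1/a}(\log B)^{b-1}$, and Bhargava \cite{Bh07} proposed, for symmetric groups, a product of local masses as the constant $c$. The abelian case is a theorem of Wright.

\begin{theorem}[\cite{Wr89}]\label{wright}
Let $G\neq1$ be a finite abelian group and $\ell$ the least prime factor of $|G|$. The number of $G$-extensions of $k$ whose discriminant has norm at most $B$ is asymptotic to $cB^{1/a}(\log B)^{b-1}$, where $c>0$, $a=|G|(1-1/\ell)$ and $b=(|G[\ell]|-1)/[k(\mu_\ell):k]$.
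\end{theorem}

Local conditions and other heights were studied by Wood \cite{Wo10} and by Frei, Loughran and Newton \cite{FLN18}. Finite Galois modules were treated by Alberts and O'Dorney \cite{AO21}. The problem has since been recast as one about rational points on the classifying stack of $G$, see \cite{ESZ23} and \cite{DY}. In that language, Loughran and Santens \cite{LS} conjectured that the leading constant is governed by a Brauer--Manin set.

These conjectures concern stacks with finite stabilizers. They do not cover groups of positive dimension, whose torsors classify algebras, hermitian forms, Lie algebras and similar objects. The closest result that we know in this direction concerns $\PGL_n$.

\begin{theorem}[\cite{LMPT18}]\label{lmpt}
Let $n\geq2$ and let $\ell$ be its least prime factor. The number of central division $k$-algebras of degree $n$ whose discriminant has norm at most $B$ is asymptotic to $cB^{1/a}(\log B)^{\ell-2}$, where $c>0$ and $a=n^2(1-1/\ell)$.
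\end{theorem}

Gundlach and Seguin \cite{GS} obtained related results for extensions of simple algebras. Both works rest on the description of the Brauer group by local invariants.

We treat all connected linear groups. In general $\Hone(k,G)$ is only a pointed set, but the abelianization theory of Kottwitz and Borovoi still yields a Poisson formula for it. This leads to the following statement, in which $\vH=\prod_{v\in\Omega_k}\Hone(k_v,G)$ and $\tau(G)=|\Pic(G)|/|\Sha^1(k,G)|$. Admissible heights, their invariants $a$, $b$, $\rho_H$, the subgroup $P_H\subseteq\Pic(G)$, the probability measure $\nu$ on $\vH$ and the Brauer--Manin set $\vH^{P_H}$ are defined in Section 3.

\begin{theorem}[Theorem \ref{main}]\label{main-intro}
Let $G$ be a connected linear $k$-group, $H$ an admissible height, and $U\subseteq\vH$ a subset defined by conditions at finitely many places. The number of $\xi\in\Hone(k,G)$ with $H(\xi)\leq B$ and $(\xi_v)_v\in U$ is
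\begin{equation*}
\left(\frac{|P_H|\,\rho_H\,\nu(U\cap\vH^{P_H})}{\tau(G)\,a^{b-1}\,\Gamma(b)}+o(1)\right)B^{1/a}(\log B)^{b-1}.
\end{equation*}
The constant is positive as soon as one torsor of finite height satisfies the conditions defining $U$.
\end{theorem}

The constant has the form that Loughran and Santens predict for finite groups. In contrast with Theorems \ref{wright} and \ref{lmpt}, the number $b$ need not be an integer.

Whenever $\Hone(k,G)$ is infinite, the norm of the product of the primes at which a torsor is non-trivial is an admissible height. It is less obvious that discriminants are admissible, since there is no general formula for their local exponents. In Section 4 we define the minimal discriminant $\disc(\xi)$ of a form $\xi$ of a tensor. This extends the discriminant of a maximal order, and every embedding of a connected reductive group in some $\SL_n$ provides an example.

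\begin{theorem}[Theorem \ref{disc}]\label{disc-intro}
Let $(V,t,\Delta)$ be a discriminant datum whose stabilizer $G$ is connected. If $\Hone(k,G)$ is infinite, then $\disc$ is an admissible height. In particular, there are an integer $a\geq1$, a rational number $b>0$ and a real number $c>0$ such that
\begin{equation*}
\#\{\xi\in\Hone(k,G):\disc(\xi)\leq B\}\sim cB^{1/a}(\log B)^{b-1}.
\end{equation*}
\end{theorem}

We do not treat arbitrary disconnected groups, as that problem contains Malle's conjecture itself. We do treat the automorphism groups of all simple groups. For an absolutely simple adjoint $k$-group $G$, let $\ff(G)$ be the conductor defined in Section 5 by means of parahoric subgroups. For $G=\PGL_1(D)$ it is the norm of the discriminant of $D$.

\begin{theorem}[Theorem \ref{simple}]\label{simple-intro}
Fix a Dynkin type other than $G_2$, $F_4$, $E_8$. The number of isomorphism classes of absolutely simple adjoint $k$-groups $G$ of this type with $\ff(G)\leq B$ is asymptotic to $cB^{1/a}(\log B)^{b-1}$, where $c>0$ and $a$, $b$ are as follows.
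\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|c|c}
type & $a$ & $b$\\ \hline
$A_1$ & $2$ & $1$\\
$A_3$ & $5$ & $1$\\
$A_{n-1}$, $n\geq3$ odd & $(n-1)(n+2)/2$ & $1$\\
$A_{n-1}$, $n\geq6$ even & $2(n-1)$ & $1/2$\\
$B_n$, $n\geq3$ & $2n$ & $1$\\
$C_n$, $n\geq2$ even & $n^2$ & $1$\\
$C_n$, $n\geq3$ odd & $n(n+1)$ & $1$\\
$D_n$, $n\geq4$ & $2n-1$ & $1$\\
$E_6$ & $26$ & $1$\\
$E_7$ & $54$ & $1$
\end{tabular}
\end{center}
\end{theorem}

Each of the three excluded types has only finitely many $k$-forms.

Section 2 collects the facts on Galois cohomology that we use and derives the Poisson formula. Theorem \ref{main-intro} is proved in Section 3 and Theorem \ref{disc-intro} in Section 4. Section 5 contains the computation of local conductors and the proof of Theorem \ref{simple-intro}.

\section{Torsors under a connected linear group}

\subsection{Notations}\,

For a field $F\supseteq k$, we write $\Gamma_F$ for its absolute Galois group. The trivial torsor is denoted by $1$. For an abelian group $A$, put $A^D=\mathrm{Hom}(A,\bQ/\bZ)$, and for $x\in\bQ/\bZ$ put $\ee(x)=\exp(2\pi ix)$. For an ideal $\fm$ of $\cO_k$, let $\Nm\fm$ be its norm and $\omega(\fm)$ the number of its prime factors. The words ``almost all'' mean ``all but finitely many''.

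A complex function $f$ of $v\in\Omega_k$ is \emph{frobenian} if there are a finite Galois extension $E/k$ and a class function $\phi$ on $\Gal(E/k)$ such that $f(v)=\phi(\Frob_v)$ for almost all $v$. The \emph{mean} of $f$ is the average value of $\phi$. By Chebotarev's theorem, a non-negative frobenian function of mean $0$ vanishes at almost all places.

Let $f$ be frobenian of mean $\beta$. Expand $\phi$ in irreducible characters. Artin $L$-functions of non-trivial irreducible characters are holomorphic and non-zero on $\re(s)\geq1$, and so is $(s-1)\zeta_k(s)$. Hence
\begin{equation}\label{frob}
\sum_{v\nmid\infty}f(v)q_v^{-s}=\beta\log\frac1{s-1}+h(s),
\end{equation}
where $h$ is holomorphic on a neighbourhood of $\re(s)\geq1$.

\subsection{Abelianization and the Poisson formula}\,

Let $G$ be a connected linear $k$-group and $F\supseteq k$ a field. Every $\alpha\in\Pic(G_F)$ is the class of a central extension of $G_F$ by $\bG_m$ \cite[Corollaire 5.7]{CT08}. Its coboundary map sends a $G$-torsor $\xi$ over an $F$-scheme $Y$ to a class $\alpha(\xi)\in\mathrm{H}^2(Y,\bG_m)$. For $F=k_v$, put $\langle\alpha,\xi\rangle=\inv_v\alpha(\xi)$. This expression is additive in $\alpha$. Restricting to $\alpha\in\Pic(G)$, we get a map
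\begin{equation*}
\mu_v:\Hone(k_v,G)\rightarrow\Pic(G)^D.
\end{equation*}
Let $M$ be the algebraic fundamental group of $G$ \cite{Bo98}. It is a finitely generated abelian group on which $\Gamma_k$ acts through a finite quotient. We use the following results of Kottwitz \cite{Ko86} and Borovoi \cite[Section 5]{Bo98}. For their formulation in terms of Picard groups, see \cite[Sections 6 and 9]{CT08} and \cite[Sections 2 and 3]{CTX09}.

\begin{theorem}\label{KB}
Let $G$ be a connected linear $k$-group.

(1) There is an isomorphism $\Pic(G_F)^D\simeq(M_{\Gamma_F})_{\tors}$, functorial in $F$.

(2) Each set $\Hone(k_v,G)$ is finite. For finite $v$, the pairing $\langle\cdot,\cdot\rangle$ induces a bijection $\Hone(k_v,G)\simeq\Pic(G_{k_v})^D$.

(3) The image of $\loc:\Hone(k,G)\rightarrow\prod_v\Hone(k_v,G)$ consists of the families $(\xi_v)$ with $\xi_v=1$ for almost all $v$ and $\sum_v\mu_v(\xi_v)=0$.

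(4) The set $\Sha^1(k,G)=\loc^{-1}(1)$ is finite. Abelianization identifies it with the corresponding subgroup of $\Hone_{\mathrm{ab}}(k,G)$, which depends only on the $\Gamma_k$-module $M$.
\end{theorem}

Fix a finite Galois extension $K/k$ such that $\Gamma_K$ acts trivially on $M$. For $\gamma\in\Gal(K/k)$, let $K^\gamma$ be its fixed field and put
\begin{equation*}
A_\gamma=\Pic(G_{K^\gamma})^D\simeq(M/(\gamma-1)M)_{\tors}.
\end{equation*}
Suppose that the finite place $v$ is unramified in $K$, and let $w\mid v$ be a place of $K$ with Frobenius $\gamma$. Then $w$ defines an embedding $K^\gamma\subseteq k_v$, and (1) and (2) give a bijection
\begin{equation}\label{local}
\Hone(k_v,G)\simeq A_\gamma.
\end{equation}
Under this bijection, $\mu_v$ is the natural map $A_\gamma\rightarrow\Pic(G)^D$. In particular, $|\Hone(k_v,G)|$ is bounded independently of $v$.

\begin{lemma}\label{poisson}
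Let $\varphi_v:\Hone(k_v,G)\rightarrow\bC$ be functions such that $\varphi_v(1)=1$ for almost all $v$ and $\sum_v\sum_{\xi\neq1}|\varphi_v(\xi)|<\infty$. Then
\begin{equation*}
\sum_{\xi\in\Hone(k,G)}\prod_v\varphi_v(\xi_v)=\frac1{\tau(G)}\sum_{\alpha\in\Pic(G)}\prod_v\ \sum_{\xi\in\Hone(k_v,G)}\ee(\langle\alpha,\xi\rangle)\varphi_v(\xi),
\end{equation*}
and both sides converge absolutely.
\end{lemma}

\begin{proof}
By twisting, the fibre of $\loc$ through a class $\xi$ is in bijection with $\Sha^1(k,{}_\xi G)$, where ${}_\xi G$ is the inner twist of $G$. Inner twisting does not change $M$. By Theorem \ref{KB} (4), every non-empty fibre therefore has $|\Sha^1(k,G)|$ elements.

By Theorem \ref{KB} (3), among the families that are trivial at almost all places, the image of $\loc$ has indicator function
\begin{equation*}
(\xi_v)\mapsto\frac1{|\Pic(G)|}\sum_{\alpha\in\Pic(G)}\prod_v\ee(\langle\alpha,\xi_v\rangle).
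\end{equation*}
Multiply by $\prod_v\varphi_v(\xi_v)$ and sum over all such families. The sum converges absolutely by hypothesis, and for each $\alpha$ it factors as stated.
\end{proof}

\section{Counting torsors by an admissible height}

In this section, $G$ is a connected linear $k$-group. The method, which writes a height zeta function as a finite sum of Euler products, follows the abelian case \cite{Wr89}, \cite{Wo10}, \cite{FLN18} and the case of $\PGL_n$ \cite{LMPT18}.

\subsection{Admissible heights}\,

A \emph{height} is a family of functions $H_v:\Hone(k_v,G)\rightarrow(0,\infty]$ such that $H_v(1)$ is finite for all $v$ and equals $1$ for almost all $v$. For $\xi\in\Hone(k,G)$, put $H(\xi)=\prod_vH_v(\xi_v)$. The value $\infty$ is allowed so that local classes can be discarded. We set $\infty^{-s}=0$.

\begin{definition}\label{admissible}
Let $a>0$. Call a non-trivial class $\xi\in\Hone(k_v,G)$ \emph{minimal} if $H_v(\xi)=q_v^a$. The height $H$ is \emph{admissible of exponent $a$} if the following conditions hold.

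(i) There is $a'>a$ such that, for almost all $v$, every non-trivial class that is not minimal satisfies $H_v(\xi)\geq q_v^{a'}$.

(ii) For each $m\in\Pic(G)^D$, the number $n_m(v)$ of minimal classes with $\mu_v(\xi)=m$ is a frobenian function of $v$.

(iii) If $b_m$ denotes the mean of $n_m$, then $b=\sum_mb_m$ is positive.

In this case we put
\begin{equation*}
P_H=\{\alpha\in\Pic(G):m(\alpha)=0\text{ whenever }b_m>0\}.
\end{equation*}
\end{definition}

Let $H$ be admissible. Fix a finite set $S$ of places, containing the archimedean ones, such that for $v\notin S$ we have $H_v(1)=1$, condition (i) holds, and $n_m(v)=0$ whenever $b_m=0$. For $v\notin S$, the group $P_H$ is then orthogonal to all minimal classes. For $\alpha\in\Pic(G)$, define
\begin{equation*}
Z_v(\alpha,s)=\sum_{\xi\in\Hone(k_v,G)}\ee(\langle\alpha,\xi\rangle)H_v(\xi)^{-s/a},\qquad b(\alpha)=\sum_mb_m\,\ee(m(\alpha)).
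\end{equation*}
Note that $b(\alpha)=b$ if $\alpha\in P_H$, and $\re(b(\alpha))<b$ otherwise.

\begin{lemma}\label{euler}
Let $T$ be a finite set of places. For $\re(s)>1$ we have
\begin{equation*}
\prod_{v\notin T}Z_v(\alpha,s)=(s-1)^{-b(\alpha)}g_{\alpha,T}(s),
\end{equation*}
where $g_{\alpha,T}$ is holomorphic on a neighbourhood of $\re(s)\geq1$. Moreover $g_{0,T}(1)>0$.
\end{lemma}

\begin{proof}
Each $Z_v(\alpha,s)$ is entire and $Z_v(0,1)>0$, so we may assume $T\supseteq S$. The function $f(v)=\sum_mn_m(v)\ee(m(\alpha))$ is frobenian of mean $b(\alpha)$. Since $|\Hone(k_v,G)|$ is bounded, for $v\notin T$ and $\sigma=\re(s)>0$ we have
\begin{equation*}
Z_v(\alpha,s)=1+f(v)q_v^{-s}+O(q_v^{-\sigma a'/a}).
\end{equation*}
Hence $\prod_{v\notin T}Z_v(\alpha,s)\exp(-f(v)q_v^{-s})$ converges absolutely and locally uniformly for $\sigma>\max(1/2,a/a')$. For $\alpha=0$ and $s=1$ all its factors are positive. We conclude by (\ref{frob}).
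\end{proof}

\subsection{The Brauer--Manin set}\,

By Lemma \ref{euler}, the limit
\begin{equation*}
\rho_H=\lim_{s\rightarrow1^+}(s-1)^b\prod_vZ_v(0,s)
\end{equation*}
exists and is positive. It is the regularized product of the local masses. Let $\nu_v$ be the probability measure on $\Hone(k_v,G)$ given by $\nu_v(\xi)=H_v(\xi)^{-1/a}/Z_v(0,1)$, and let $\nu$ be the product measure on $\vH=\prod_v\Hone(k_v,G)$.

For $v\notin S$, the classes that are neither trivial nor minimal have total measure $O(q_v^{-a'/a})$. By the Borel--Cantelli lemma, the set
\begin{equation*}
\vH'=\{(\xi_v)\in\vH:\xi_v\text{ is trivial or minimal for almost all }v\}
\end{equation*}
has measure $1$. On $\vH'$ the sum $\sum_v\langle\alpha,\xi_v\rangle$ is finite for each $\alpha\in P_H$. We define
\begin{equation*}
\vH^{P_H}=\Big\{(\xi_v)\in\vH':\sum_v\langle\alpha,\xi_v\rangle=0\text{ for all }\alpha\in P_H\Big\}.
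\end{equation*}
Thus $P_H$ plays the role of the partially unramified Brauer group of \cite{LS}.

\subsection{The asymptotic formula}\,

We use Delange's Tauberian theorem \cite[Th\'eor\`eme III]{De54} in the following form. Let $x_1,x_2,\dots$ be positive real numbers such that $\sum_ix_i^{-s}$ converges for $\re(s)>1$. Suppose that it equals there a finite sum $\sum_{j\geq0}g_j(s)(s-1)^{-\beta_j}$, where each $g_j$ is holomorphic on a neighbourhood of $\re(s)\geq1$. Suppose also that $\beta_0>0$, that $g_0(1)\neq0$, and that $\re(\beta_j)<\beta_0$ for $j>0$. Then
\begin{equation*}
\#\{i:x_i\leq x\}\sim\frac{g_0(1)}{\Gamma(\beta_0)}\,x(\log x)^{\beta_0-1}.
\end{equation*}

\begin{theorem}\label{main}
Let $G$ be a connected linear $k$-group, $H$ an admissible height of exponent $a$, and $U\subseteq\vH$ a subset defined by conditions at finitely many places. Then
\begin{equation*}
\#\{\xi\in\Hone(k,G):\loc(\xi)\in U,\ H(\xi)\leq B\}=(c(U)+o(1))B^{1/a}(\log B)^{b-1},
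\end{equation*}
where
\begin{equation*}
c(U)=\frac{|P_H|\,\rho_H\,\nu(U\cap\vH^{P_H})}{\tau(G)\,a^{b-1}\,\Gamma(b)}.
\end{equation*}
We have $c(U)>0$ if and only if $\loc(\xi)\in U$ for some $\xi$ of finite height. In particular $c(\vH)>0$.
\end{theorem}

\begin{proof}
By additivity, we may assume that $U$ is defined by $\xi_v=\eta_v$ for $v\in T$, where $T\supseteq S$ is finite. For $\re(s)>1$, Lemma \ref{poisson} gives
\begin{equation}\label{zeta}
Z_U(s):=\sum_{\loc(\xi)\in U}H(\xi)^{-s/a}=\frac1{\tau(G)}\sum_{\alpha\in\Pic(G)}F_\alpha(s),
\end{equation}
where
\begin{equation*}
F_\alpha(s)=\prod_{v\in T}\ee(\langle\alpha,\eta_v\rangle)H_v(\eta_v)^{-s/a}\prod_{v\notin T}Z_v(\alpha,s).
\end{equation*}
By Lemma \ref{euler}, the function $(s-1)^{b(\alpha)}F_\alpha(s)$ is holomorphic on a neighbourhood of $\re(s)\geq1$.

Let $\alpha\in P_H$. For $v\notin T$ and real $s\geq1$, we have $Z_v(\alpha,s)/Z_v(0,s)=1+O(q_v^{-a'/a})$ uniformly in $s$. Therefore
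\begin{align*}
\lim_{s\rightarrow1^+}(s-1)^bF_\alpha(s)
&=\rho_H\prod_{v\in T}\ee(\langle\alpha,\eta_v\rangle)\nu_v(\eta_v)\prod_{v\notin T}\frac{Z_v(\alpha,1)}{Z_v(0,1)}\\
&=\rho_H\int_{U\cap\vH'}\ee\Big(\sum_v\langle\alpha,\xi_v\rangle\Big)\,d\nu,
\end{align*}
the second equality by dominated convergence. For $\alpha\notin P_H$ the limit is $0$. Summing over $\alpha$ and using orthogonality of characters, we find
\begin{equation}\label{limit}
\lim_{s\rightarrow1^+}(s-1)^bZ_U(s)=\frac{|P_H|\,\rho_H\,\nu(U\cap\vH^{P_H})}{\tau(G)}.
\end{equation}

If no class of finite height has its localization in $U$, then $Z_U=0$. In this case $c(U)=0$ by (\ref{limit}), and the theorem holds.

Otherwise, let $\xi^0$ be such a class, and let $T'\supseteq T$ be a finite set outside which $\xi^0$ is trivial. Consider the families that agree with $\xi^0$ on $T'$ and are trivial or minimal at every other place. They lie in $U\cap\vH^{P_H}$ by Theorem \ref{KB} (3). Their measure is an absolutely convergent product of positive numbers, so the limit (\ref{limit}) is positive. We now apply Delange's theorem to (\ref{zeta}), with the terms $\alpha\in P_H$ grouped as the main term and with $x=B^{1/a}$.
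\end{proof}

\begin{corollary}\label{radical}
Let $R(\xi)$ be the product of the $q_v$ over the finite places with $\xi_v\neq1$, and put
\begin{equation*}
b=\frac1{[K:k]}\sum_{\gamma\in\Gal(K/k)}(|A_\gamma|-1).
\end{equation*}
If $b=0$, then $\Hone(k,G)$ is finite. If $b>0$, then $R$ is admissible of exponent $1$, and the number of $\xi$ with $R(\xi)\leq B$ is asymptotic to $cB(\log B)^{b-1}$ with $c>0$. In this case $P_R$ is the kernel of $\Pic(G)\rightarrow\prod_\gamma\Pic(G_{K^\gamma})$.
\end{corollary}

\begin{proof}
If $b=0$, then $\Hone(k_v,G)$ is trivial for almost all $v$ by (\ref{local}), and finiteness follows from Lemma \ref{poisson} with $\varphi_v=1$. In general, (\ref{local}) shows that $n_m(v)$ is the number of non-zero elements of $A_{\Frob_v}$ mapping to $m$. The remaining assertions follow from the definitions and Theorem \ref{main}.
\end{proof}

\begin{remark}
The condition imposed by $P_H$ cannot be dropped. Let $K/k$ be biquadratic and $G=\mathrm{Res}_{K/k}(\bG_m)/\bG_m$, so that $\Hone(k,G)=\Br(K/k)$. Here $\Pic(G)\simeq\bZ/4$ and $A_\gamma\simeq\bZ/2$ for $\gamma\neq1$. Hence $b=3/4$ and $|P_R|=2$. If exactly two places have local degree $4$, then a global class has order $4$ at one of them if and only if it has order $4$ at the other. For the measure $\nu$, these two events are independent.
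\end{remark}

\section{Counting forms of a tensor by discriminant}

\subsection{Discriminant data}\,

\begin{definition}
A \emph{discriminant datum} $(V,t,\Delta)$ consists of a representation $V$ of $\GL_n$ over $k$ with a chosen $\cO_k$-lattice, a vector $t\in V(k)$, and a polynomial function $\Delta$ on $V$, subject to the following conditions.

(i) The scalar matrices act on $V$ with positive weights.

(ii) There is an integer $e$ with $\Delta(gx)=\det(g)^e\Delta(x)$, and $\Delta(t)\neq0$.

(iii) The orbit $X$ of $t$ is closed in the open subset $\{\Delta\neq0\}$ of $V$.
\end{definition}

Let $G$ be the stabilizer of $t$. Since $X=\GL_n/G$ is affine, $G$ is reductive. By Hilbert's Theorem 90, for every field $F\supseteq k$ the set $\Hone(F,G)$ is the set of $\GL_n(F)$-orbits on $X(F)$. The class of a point $x$ is the fibre of $\GL_n\rightarrow X$ over $x$. For a finite place $v$ and $\xi\in\Hone(k_v,G)$, put
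\begin{equation*}
\delta_v(\xi)=\min\{v(\Delta(x)):x\in X(k_v)\cap V(\cO_v)\text{ has class }\xi\}.
\end{equation*}
The set on the right is bounded below, and it is non-empty by (i). For $\xi\in\Hone(k,G)$, the \emph{minimal discriminant} is $\disc(\xi)=\prod_{v\nmid\infty}q_v^{\delta_v(\xi_v)}$.

\begin{remark}
(1) The structure constants of a separable algebra form such a datum, with $\Delta$ the determinant of the trace form. So do those of a semisimple Lie algebra, with the Killing form. Condition (iii) holds because a degeneration with $\Delta\neq0$ is again separable or semisimple, hence rigid. Here $\delta_v$ is the least valuation of the discriminant of an order.

(2) Every connected reductive subgroup $G\subseteq\SL_n$ is the stabilizer of a datum. Indeed, the graded ring $k[\mathrm{Mat}_n]^G$ is generated by its pieces of degrees $1,\dots,N$ for some $N\geq n$. Take for $V$ the dual of their sum, for $t$ the image of the identity matrix, and for $\Delta$ the determinant.
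\end{remark}

For the rest of this section, $(V,t,\Delta)$ is a discriminant datum with connected stabilizer $G$.

\subsection{Local discriminant exponents}\,

\begin{lemma}\label{bounded}
There is a constant $C$ such that, for almost all $v$, we have $\delta_v(1)=0$ and $1\leq\delta_v(\xi)\leq C$ for every $\xi\neq1$.
\end{lemma}

\begin{proof}
Spread out the data over a ring of $S$-integers. We may assume that $t$ and $\Delta$ are integral, that $\Delta(t)$ is a unit, and that $G$ extends to a smooth subgroup scheme $\mathcal G\subseteq\GL_n$ with connected fibres. We may also assume that $X$ extends to a closed subscheme $\mathcal X$ of $\{\Delta\neq0\}$ over which $\GL_n$ is a $\mathcal G$-torsor.

Let $v\notin S$. Then $\delta_v\geq0$ and $\delta_v(1)=0$. If $\delta_v(\xi)=0$, then $\xi$ is the class of a point of $\mathcal X(\cO_v)$. It therefore extends to a $\mathcal G$-torsor over $\cO_v$, which is trivial by Lang's theorem and Hensel's lemma.

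For the upper bound we use \cite[Theorem 1.2]{CGR08}: there is a finite $k$-subgroup $\Phi\subseteq G$ such that $\Hone(F,\Phi)\rightarrow\Hone(F,G)$ is surjective for every field $F\supseteq k$. Represent $\xi$ by a cocycle $z$ with values in $\Phi(E)$, where $E/k_v$ is a Galois extension of degree bounded in terms of $\Phi$. For almost all $v$, this extension is tame and $\Phi(E)\subseteq\GL_n(\cO_E)$.

Let $\Lambda$ be the set of invariants of $\cO_E^n$ under the semilinear action $\sigma*u=z_\sigma\sigma(u)$. Let $(c_i)$ be an $\cO_v$-basis of $\cO_E$ and $(c_i^*)$ its dual basis for the trace form. Then
\begin{equation*}
u=\sum_ic_i^*\sum_{\sigma\in\Gal(E/k_v)}\sigma*(c_iu)\qquad(u\in\cO_E^n).
\end{equation*}
If $\pi$ is a uniformizer of $k_v$, tameness gives $\pi c_i^*\in\cO_E$. Hence $\pi\cO_E^n\subseteq\cO_E\Lambda$.

Let $g$ be a matrix whose columns form a basis of $\Lambda$, so that $z_\sigma\sigma(g)=g$. Then $h=\pi g^{-1}$ has entries in $\cO_E$, and it satisfies $0\leq v(\det h)\leq n$ and $h^{-1}\sigma(h)=z_\sigma$. Thus $ht$ is a point of $X(k_v)$ of class $\xi$. Its coordinates are fixed polynomials in the entries of $h$ and in $\det(h)^{-1}$. So, for almost all $v$, their valuations are bounded below independently of $v$ and $\xi$. By condition (i), there is an integer $N$, also independent of $v$ and $\xi$, such that $x=(\pi^Nh)t$ is integral. By condition (ii), $v(\Delta(x))\leq|e|\,n(N+1)$.
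\end{proof}

The next lemma is the main point. We do not compute $\delta_v$. Instead we combine two elimination theorems, as in the work of Denef and Loeser \cite{DL01}. Let $F$ be a number field.

\smallskip
(E1) Consider a first-order formula of the language of valued fields, with coefficients in $F$, whose free variables range over the residue field. There is a formula of the language of rings that is equivalent to it over almost all completions of $F$. This follows from \cite{Pa89}, see also \cite{DL01}.

\smallskip
(E2) Consider a sentence built from formulas of the language of rings and from conditions prescribing the Frobenius class of a point in a finite \'etale Galois cover, all defined over $F$. There is a finite Galois extension $F'/F$ such that, for almost all places of $F$, the truth of the sentence in the residue field depends only on the Frobenius class of the place in $\Gal(F'/F)$. This is Galois stratification, see \cite[Chapters 30 and 31]{FJ08} and \cite[Section 2]{DL01}.

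\begin{lemma}\label{frobenian}
For every integer $c$ and every $m\in\Pic(G)^D$, the function
\begin{equation*}
v\mapsto\#\{\xi\in\Hone(k_v,G):\delta_v(\xi)\leq c,\ \mu_v(\xi)=m\}
\end{equation*}
is frobenian.
\end{lemma}

\begin{proof}
Fix $\gamma\in\Gal(K/k)$ and $\lambda\in A_\gamma$, and put $F=K^\gamma$. Let $N\geq2$ be an integer that kills the finite group $\Pic(G_F)$. For $\alpha\in\Pic(G_F)$, choose $j_\alpha\in\bZ$ with $\lambda(\alpha)=j_\alpha/N$. The torsor $\GL_n\rightarrow X$ and the element $\alpha$ define a class in $\Br(X_F)$. As $X$ is smooth and affine, this class is represented by an Azumaya algebra $\cA_\alpha$.

Let $Y'$ be the variety of $N$-tuples of distinct points of the affine line, and let $Y$ be its quotient by the cyclic shift $\sigma$. Then $Y'\rightarrow Y$ is a finite \'etale Galois cover with group $\langle\sigma\rangle$. Over a finite field with $q$ elements, $Y$ has a point with Frobenius $\sigma$. It is the image of $(\theta,\theta^q,\dots,\theta^{q^{N-1}})$, where $\theta$ generates the extension of degree $N$.

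Let $L$ be a non-archimedean completion of $F$, with residue field $\kappa$ and uniformizer $\pi$. A point $y\in Y(\kappa)$ determines an unramified cyclic \'etale $L$-algebra $(E_y,\sigma)$, namely the fibre of $Y'\rightarrow Y$ over any integral lift of $y$. Consider the following condition $\psi(y)$:
\begin{quote}
there is $x\in X(L)$ with integral coordinates and with $\Delta(x)$ of valuation at most $c$ such that, for every $\alpha\in\Pic(G_F)$, the algebra $\cA_\alpha(x)$ is Brauer equivalent to the cyclic algebra $(E_y,\sigma,\pi^{j_\alpha})$.
\end{quote}
This condition does not depend on the lift of $y$ or on $\pi$, so we may quantify over both. Brauer equivalence of two algebras of given degrees amounts to the existence of an isomorphism between a tensor product and a matrix algebra. Hence $\psi(y)$ is a first-order formula with coefficients in $F$. By (E1), for almost all $L$ it is equivalent to a fixed formula of the language of rings in $\kappa$. So (E2) applies to the sentence
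\begin{equation}\label{sentence}
\text{there is $y\in Y(\kappa)$ with Frobenius $\sigma$ such that $\psi(y)$ holds.}
\end{equation}
Let $F'_{\gamma,\lambda}$ be the resulting Galois extension of $F$.

Now let $w\mid v$ be an unramified place of $K$ with Frobenius $\gamma$, and let $L$ be the completion of $F$ at $w$, so that $L=k_v$. If $y$ has Frobenius $\sigma$, then $(E_y,\sigma,\pi^{j_\alpha})$ has invariant $\lambda(\alpha)$. If $x$ has class $\xi$, then $\cA_\alpha(x)$ has invariant $\langle\alpha,\xi\rangle$. Thus, for almost all such $w$, the sentence (\ref{sentence}) says exactly that the class corresponding to $\lambda$ under (\ref{local}) has $\delta_v\leq c$.

Finally, let $K'/k$ be a finite Galois extension containing $K$ and all the fields $F'_{\gamma,\lambda}$. For almost all $v$, the Frobenius in $\Gal(K'/k)$ of a place above $v$ determines $\gamma$, and it determines the truth of (\ref{sentence}) for every $\lambda\in A_\gamma$. Since $\mu_v$ is the natural map $A_\gamma\rightarrow\Pic(G)^D$, it determines the number in the statement.
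\end{proof}

\begin{theorem}\label{disc}
Let $(V,t,\Delta)$ be a discriminant datum whose stabilizer $G$ is connected, and assume that $\Hone(k,G)$ is infinite. Then $\disc$ is an admissible height whose exponent $a$ is an integer. In particular,
\begin{equation*}
\#\{\xi\in\Hone(k,G):\disc(\xi)\leq B\}\sim cB^{1/a}(\log B)^{b-1}
\end{equation*}
with $b\in\bQ_{>0}$ and $c>0$.
\end{theorem}

\begin{proof}
Put $H_v=q_v^{\delta_v}$ at finite places and $H_v=1$ at archimedean places. This is a height by Lemma \ref{bounded}. For $j\geq1$, let $n_{j,m}(v)$ be the number of classes with $\delta_v(\xi)=j$ and $\mu_v(\xi)=m$. By Lemma \ref{frobenian}, these functions are frobenian.

By Corollary \ref{radical}, some $A_\gamma$ is non-zero. So $\Hone(k_v,G)$ is non-trivial for infinitely many $v$, and Lemma \ref{bounded} shows that some $n_{j,m}$ has positive mean. Let $a$ be the least $j$ for which this happens. For almost all $v$, every non-trivial class then has $\delta_v=a$ or $\delta_v\geq a+1$. Thus Definition \ref{admissible} holds with $a'=a+1$ and $n_m=n_{a,m}$. The mean of an integer-valued frobenian function is rational. The asymptotic formula follows from Theorem \ref{main}.
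\end{proof}

\section{Counting absolutely simple groups}

\subsection{The conductor}\,

Let $G$ be an absolutely simple adjoint $k$-group and $v$ a finite place. For a point $x$ of the Bruhat--Tits building of $G$ over $k_v$, let $\overline G_x$ be the maximal reductive quotient of the special fibre of the corresponding parahoric group scheme. We define
\begin{equation*}
f_v(G)=\dim G-\max_x\dim\overline G_x,\qquad\ff(G)=\prod_{v\nmid\infty}q_v^{f_v(G)}.
\end{equation*}
Thus $f_v(G)=0$ exactly when $G$ has a reductive model over $\cO_v$. This happens when $G_{k_v}$ is quasi-split and splits over an unramified extension.

Suppose that the Dynkin diagram has a non-trivial automorphism. The Galois action on it is then given by an \'etale $k$-algebra $L$, which is cubic in type $D_4$ and quadratic otherwise. Let $D_L$ be the norm of its discriminant and $G^L$ the quasi-split adjoint group that it defines. The isomorphism classes of groups with a given $L$ are the $\Aut(L)$-orbits on $\Hone(k,G^L)$. Locally, the trivial class is the only one that gives a quasi-split group. If the diagram has no automorphism, we put $L=k$.

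Adjoint groups satisfy the Hasse principle \cite[Theorem 6.22]{PR94}. So a class in $\Hone(k,G^L)$ is determined by its local components.

For the types with a diagram automorphism, put
\begin{equation*}
r=\begin{cases}
(n-1)(n+2)/2&\text{in type }A_{n-1},\ n\geq3\text{ odd},\\
(n+1)(n-2)/2&\text{in type }A_{n-1},\ n\geq4\text{ even},\\
2n-1&\text{in type }D_n,\ n\geq4,\\
26&\text{in type }E_6.
\end{cases}
\end{equation*}

\begin{lemma}\label{table}
Let $v\nmid6$ be a finite place.

(1) Suppose that $L$ is unramified at $v$ and that $G_{k_v}$ is not quasi-split. Then $f_v(G)$ is as follows:
\begin{itemize}
\item $n^2(1-1/d)$ in inner type $A_{n-1}$, where $d>1$ is the index of the underlying algebra;
\item $2(n-1)$ in outer type $A_{n-1}$, where $n$ is necessarily even;
\item $2n$ in type $B_n$;
\item $n^2$ in type $C_n$ with $n$ even, and $n(n+1)$ with $n$ odd;
\item at least $4(n-1)$ in type $D_n$;
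\item $48$ in type $E_6$ and $54$ in type $E_7$.
\end{itemize}

(2) Suppose that $L$ is ramified at $v$ and that $G_{k_v}$ is quasi-split. Then $f_v(G)$ is $r$ times the valuation of the discriminant of $L$.

(3) Suppose that $L$ is ramified at $v$ and that $G_{k_v}$ is not quasi-split. Then the discriminant of $L$ has valuation $1$ and $f_v(G)\geq r+1$. In type $D_4$ we have $f_v(G)=19$.
\end{lemma}

\begin{proof}
We use \cite[Sections 3.5 and 4]{Ti79}. Frobenius acts on the local Dynkin diagram of $G$ over the maximal unramified extension $k_v^{\mathrm{nr}}$. Maximal parahoric subgroups correspond to its orbits on the vertices. The absolute rank of $\overline G_x$ is the rank of $G$ over $k_v^{\mathrm{nr}}$, and its Dynkin diagram is obtained by deleting the orbit. If $G_{k_v}$ is not quasi-split, no special vertex is fixed.

(1) Here the diagram is the extended Dynkin diagram, and $f_v(G)$ is the least number of roots lost by deleting an orbit.

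In inner type $A_{n-1}$, Frobenius is a rotation of order $d$, and $d$ copies of $A_{n/d-1}$ remain. In outer type it is a reflection without a fixed vertex. The best choice is then two adjacent vertices, which leaves $A_{n-2}$.

In type $B_n$, the remaining systems are $D_i\times B_{n-i}$ for $1\leq i\leq n$, and the largest is $D_n$. In type $C_n$ they are $C_i\times A_{n-2i-1}\times C_i$ for $0\leq i\leq n/2$, with $4i^2+(n-2i)(n-2i-1)$ roots. This is a convex function of $i$. Its maximum is $n^2$ for $n$ even and $n(n-1)$ for $n$ odd, out of $2n^2$ roots.

In type $D_n$, an orbit contains either an interior vertex or two end vertices. In the first case we lose at least $4i(n-i)$ roots for some $2\leq i\leq n-2$. In the second case the remaining system lies in $D_{n-1}$ or $A_{n-1}$, so we lose at least $4(n-1)$ or $n(n-1)$ roots. All these numbers are at least $4(n-1)$.

In type $E_6$, Frobenius is a rotation of order $3$, and the remaining systems are $D_4$, $A_1^4$ and $A_2^3$. In type $E_7$ they are $E_6$, $D_4\times A_1^2$, $A_2^3$, $A_3^2\times A_1$ and $A_7$. This gives $72-24=48$ and $126-72=54$.

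(2) and (3). Suppose first that inertia acts with order $2$. Up to isogeny, deleting a single vertex gives $\Sp_{2i}\times\SO_{n-2i}$ in type $A_{n-1}$, and $\SO_{2i+1}\times\SO_{2n-2i-1}$ in type $D_n$. The largest dimension is that of $\Sp_n$ in type $A_{n-1}$ with $n$ even, of $\SO_n$ with $n$ odd, and of $\SO_{2n-1}$ in type $D_n$. In type $E_6$ it is that of $F_4$. In each case the codimension is $r$, and it is attained only at special vertices. So $f_v(G)=r$ if $G_{k_v}$ is quasi-split, and $f_v(G)>r$ otherwise.

For the non-quasi-split group of type $D_4$, Frobenius reverses a chain of four vertices. The two orbits leave $A_2$ and $A_1^2$ in rank $3$. Hence $f_v(G)=28-9=19$.

If inertia acts with order $3$, then $G_{k_v}$ is quasi-split of type $D_4$, and the largest quotient is $G_2$. So $f_v(G)=14=2r$, while the discriminant of $L$ has valuation $2$.
\end{proof}

\subsection{Counting the algebras $L$}\,

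We use the following facts. The number of quadratic field extensions $L/k$ with $D_L\leq X$ and with prescribed completions at finitely many places is asymptotic to a positive constant times $X$. The same holds for non-Galois cubic extensions \cite{DW88}. The number of cyclic cubic extensions is $o(X)$ by Theorem \ref{wright}. In particular, there are $O(X)$ quadratic or cubic \'etale algebras with $D_L\leq X$, for all $X>0$.

By Kummer theory, the number of quadratic \'etale algebras with a given discriminant is bounded in terms of $k$. So, for a squarefree ideal $\fm$,
\begin{equation}\label{divisible}
\#\{L\text{ quadratic}:D_L\leq X,\ L\text{ is ramified at all }v\mid\fm\}\ll X/\Nm\fm.
\end{equation}

\begin{lemma}\label{inert}
Let $L/k$ be a quadratic field extension. Let $I_L(z)$ be the number of squarefree ideals of norm at most $z$ all of whose prime factors are inert in $L$. For $\varepsilon>0$ and $z\geq1$,
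\begin{equation*}
I_L(z)\ll_{k,\varepsilon}D_L^\varepsilon\,z(\log2z)^{-1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
The number of such ideals of a given norm is a multiplicative function, bounded by the $[k:\bQ]$-fold divisor function. The standard upper bound for non-negative multiplicative functions \cite[Section III.3]{Te15} gives
\begin{equation*}
I_L(z)\ll_k\frac z{\log2z}\exp\Big(\sum_{q_v\leq z,\ v\text{ inert}}q_v^{-1}\Big).
\end{equation*}
The places with $q_v\leq\exp(D_L^\varepsilon)$ contribute at most $\varepsilon\log D_L+O(1)$ to the sum. Let $\chi$ be the quadratic character of $L/k$. For $y\geq\exp(D_L^\varepsilon)$, the Siegel--Walfisz theorem for Hecke characters \cite{Mi56} gives $\sum_{q_v\leq y}\chi(v)\ll_{k,\varepsilon}y(\log y)^{-2}$. By partial summation, the remaining places contribute at most $\frac12\log\log3z+O_{k,\varepsilon}(1)$.
\end{proof}

\subsection{The asymptotic formula for simple groups}\,

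\begin{theorem}\label{simple}
Fix a Dynkin type other than $G_2$, $F_4$, $E_8$, and let $a$ and $b$ be as in the table of Theorem \ref{simple-intro}. Let $N(B)$ be the number of isomorphism classes of absolutely simple adjoint $k$-groups of this type with $\ff(G)\leq B$. Then $N(B)\sim cB^{1/a}(\log B)^{b-1}$ for some $c>0$.
\end{theorem}

\begin{proof}
There are three cases. In the last two, the main term comes from varying the inner twist and from varying $L$ respectively.

\smallskip
\emph{Case 1: types $A_1$, $B_n$, $C_n$, $E_7$.} The groups are classified by $\Hone(k,G_0)$, where $G_0$ is split adjoint, and $M=\bZ/2$. At each finite place there is one non-trivial class, and $\mu_v$ sends it to the non-zero element. By Lemma \ref{table} (1), the conductor is admissible with the stated exponent and with $b=1$. Apply Theorem \ref{main}.

\smallskip
\emph{Case 2: type $A_{n-1}$ with $n\geq6$ even.} Here $a=2(n-1)$ is smaller than both $r$ and $n^2/2$. Let $N_L(B)$ be the contribution of a given $L$. For $L=k\times k$, the conductor is admissible of exponent $n^2/2$, so $N_L(B)$ is negligible.

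Let $L$ be a field. By Lemma \ref{table} (1), the conductor is an admissible height of exponent $a$ on $\Hone(k,G^L)$. Indeed, at almost every inert place the unique non-trivial class is minimal, and it has non-zero image in $\Pic(G^L)^D=\bZ/2$. At split places there is no minimal class. Thus $b=1/2$.

By the Hasse principle, a global class is fixed by $\Aut(L)$ if and only if all its local components are. The fixed classes are therefore counted by the height obtained by setting $H_v=\infty$ on the local classes that are not fixed. The trivial and minimal classes are fixed, so this height is admissible with the same $a$ and $b$. The number of orbits is the average of the two counts. Theorem \ref{main} now gives
\begin{equation}\label{fixedL}
N_L(B)\sim c_LB^{1/a}(\log B)^{-1/2},\qquad c_L>0.
\end{equation}

To sum over $L$, we need a uniform bound. There are $O_\varepsilon(D_L^\varepsilon)$ choices for the local components at the places that divide $6\infty$ or ramify in $L$. These places contribute $\gg D_L^r$ to the conductor. Among the other places, let $\fm$ be the product of the split ones at which the class is non-trivial. Put $\theta=n^2/(2a)>1$ and $y=C_0(B/D_L^r)^{1/a}$, where $C_0$ is a sufficiently large constant. By Lemma \ref{table},
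\begin{equation*}
N_L(B)\ll D_L^\varepsilon\sum_{\Nm\fm^\theta\leq y}n^{\omega(\fm)}I_L(y/\Nm\fm^\theta).
\end{equation*}
For $z=y/\Nm\fm^\theta\geq1$ and $B\geq2$, we have $\log B\ll\log(2z)\log(2D_L\Nm\fm)$. So Lemma \ref{inert} yields
\begin{equation*}
\frac{N_L(B)}{B^{1/a}(\log B)^{-1/2}}\ll D_L^{-r/a+3\varepsilon}\sum_\fm n^{\omega(\fm)}\Nm\fm^{-\theta+\varepsilon}\ll D_L^{-r/a+3\varepsilon}
\end{equation*}
for small $\varepsilon$. Since $r/a>1$, the right side is summable over $L$ for small $\varepsilon$. By (\ref{fixedL}) and dominated convergence, the theorem holds with $c=\sum_Lc_L$.

\smallskip
\emph{Case 3: the remaining types.} Here $a=r$. By Lemma \ref{table} (1), a non-quasi-split group has $f_v\geq r+1$ at every place $v\nmid6$ where $L$ is unramified. In type $A_{n-1}$ with $n$ odd, this is the inequality $2n^2/3>(n-1)(n+2)/2$. In the other types it is immediate.

Let $T$ be a finite set of places containing those that divide $6\infty$. Let $N_T(B)$ count the groups of conductor at most $B$ that are quasi-split outside $T$. By Theorem \ref{KB} (3) and the Hasse principle, the groups with a given $L$ that are quasi-split outside $T$ correspond to the $\Aut(L)$-orbits on
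\begin{equation}\label{finiteset}
\Big\{(\xi_v)\in\prod_{v\in T}\Hone(k_v,G^L):\sum_{v\in T}\mu_v(\xi_v)=0\Big\}.
\end{equation}
By Lemma \ref{table} (2), the conductor of such a group is $D_L^r$ times a factor that depends only on the local data at $T$.

Suppose that $L$ is a quadratic field, or in type $D_4$ the product of $k$ and a quadratic field. Then $\Aut(L)$ is generated by the involution of that field, which acts trivially on $M_{\Gamma_k}$. So the set (\ref{finiteset}), with its action and its local conductors, depends only on the completions of that field at $T$. If $L$ is a non-Galois cubic field, then $\Aut(L)$ and $M_{\Gamma_k}$ are trivial, and the same conclusion holds. The other algebras $L$ contribute $o(B^{1/r})$. Summing over the finitely many possible completions, we obtain
\begin{equation}\label{truncated}
N_T(B)\sim c_TB^{1/r},\qquad c_T>0.
\end{equation}
The constants $c_T$ are non-decreasing in $T$.

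It remains to bound the groups that were left out. Given $G$, let $\fm$ be the product of the primes $v\nmid6$ at which $G$ is not quasi-split. Write $\fm=\fm_1\fm_2$, where $\fm_2$ collects the primes that ramify in $L$. For given $L$ and $\fm$ there are $O(C^{\omega(\fm)})$ groups, where $C$ depends only on the type. By Lemma \ref{table},
\begin{equation*}
\ff(G)\gg D_L^r\,\Nm\fm_1^{r+1}\,\Nm\fm_2,\qquad\text{and}\qquad\ff(G)\gg D_L^r\,\Nm\fm^{r+1}\text{ in type }D_4.
\end{equation*}
Use (\ref{divisible}) when $L$ is quadratic and the bound $O(X)$ when $L$ is cubic. In both cases, for given $\fm_1$ and $\fm_2$ there are $O(B^{1/r}\Nm\fm^{-1-1/r})$ possibilities for $L$. Therefore
\begin{equation*}
N(B)-N_T(B)\ll B^{1/r}\sum_\fm(2C)^{\omega(\fm)}\Nm\fm^{-1-1/r},
\end{equation*}
where $\fm$ runs over the squarefree ideals with a prime factor outside $T$, and the implied constant is independent of $T$. The sum converges, and it tends to $0$ as $T$ grows. Together with (\ref{truncated}), this shows that $c=\sup_Tc_T$ is finite and that $N(B)\sim cB^{1/r}$.
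\end{proof}

\end{document}
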